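\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\w}{\omega}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
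\numberwithin{equation}{section}

\begin{document}
\title[Symplectic isotopy of surfaces]{Symplectic isotopy of surfaces with positive Chern number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that homologous connected symplectic surfaces with positive first Chern number in a closed symplectic $4$-manifold are Hamiltonian isotopic. The result applies to every blow-up of a rational or irrational ruled surface and to every symplectic form, and it fails for Chern number zero. We also prove a version relative to a fixed configuration of curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This note is about isotopy classes of symplectic surfaces in $4$-manifolds, with non-minimal ruled surfaces as the main case.

Let $(M,\w)$ be a closed connected symplectic $4$-manifold with canonical class $K=-c_1$. We identify $H_2(M;\ZZ)$ with $H^2(M;\ZZ)$. Surfaces are closed and embedded, and symplectic surfaces are oriented by $\w$. We call $M$ \emph{irrational ruled} if it is an $S^2$-bundle over a surface of genus $h\ge1$, or a blow-up of one. In that case $F$ is the class of a symplectic fiber.

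Buse and Li \cite{BL} study the symplectomorphism groups of such manifolds by sorting almost complex structures according to the embedded curves they carry. The curves are recorded only by their homology classes. Their paper concerns isotopy of maps, and it sets aside the companion problem for submanifolds. That problem asks whether anything is lost in passing from a symplectic surface to its class.

\subsection{Statement of the problem and results}

\begin{conj}[Symplectic isotopy problem for positive Chern number]\label{conj}
If $c_1(A)>0$, then any two connected symplectic surfaces in the class $A$ are isotopic through symplectic surfaces.
\end{conj}

This is the range in which Shevchishin \cite{She} hoped for a positive answer. For spheres it follows from the methods of Gromov and McDuff \cite{Gro,McD90}. In $\CP^2$ it was proved in degrees $1$ and $2$ by Gromov, in degree $3$ by Sikorav \cite{Sik}, up to degree $6$ by Shevchishin, and up to degree $17$ by Siebert and Tian \cite{ST}. The last paper also treats surfaces of degree at most $7$ over the base of an $S^2$-bundle over $S^2$. See \cite{Aur} for a survey and \cite{AAK} for a recent application. We prove the conjecture in general.

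\begin{thm}\label{main}
Let $(M,\w)$ be a closed symplectic $4$-manifold, and let $C_0$ be a connected symplectic surface whose class $A$ satisfies $c_1(A)>0$.
\begin{enumerate}
\item Every connected symplectic surface in the class $A$ is the image of $C_0$ under a Hamiltonian diffeomorphism.
\item For generic $\w$-tame $J$, the space of embedded connected $J$-holomorphic curves in the class $A$ is nonempty and connected.
\end{enumerate}
\end{thm}

Unless $C_0$ is an exceptional sphere, the hypothesis forces $M$ to be rational or ruled. There is no restriction on the number of blow-ups, the genus of the base, the genus of $C_0$, or the class of $\w$.

The hypothesis cannot be weakened to $c_1(A)\ge0$. Take $T^2\times S^2$ with a product form, coordinates $(x,y)\in\RR^2/\ZZ^2$, and an affine coordinate $w$ on the sphere. The tori $\{w^2=e^{2\pi ix}\}$ and $\{w^2=e^{2\pi iy}\}$ are symplectic, connected and homologous, with $c_1=0$. They carry different subgroups of $\pi_1$, so they are not isotopic. Infinite families with $c_1\le0$ were found by Fintushel--Stern \cite{FS} and Smith \cite{Smi}.

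The theorem has a relative version. Let $\mS$ be a finite union of connected symplectic surfaces $S_j$. Say that a connected symplectic surface $C$ is \emph{in positive position} if it meets $\mS$ transversally at smooth points, and some $\w$-tame almost complex structure makes $C$ and all the $S_j$ holomorphic.

\begin{thm}\label{relative}
Let $c_1(A)>0$ and $A\cdot A\ge0$. If $M$ is irrational ruled, assume that
\begin{equation}\label{sec}
A\cdot S_j\ge h\quad\text{whenever}\quad S_j\cdot F=1 .
\end{equation}
Then any two surfaces in positive position in the class $A$ are isotopic through surfaces in positive position.
\end{thm}

The $S_j$ may have any genus and self-intersection, so the theorem applies on nongeneric strata like those of \cite{BL}. Statements of this kind for a line in $\CP^2$ appear in Golla--Starkston \cite{GS}.

Uniqueness gives the comparison with complex geometry.

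\begin{cor}\label{complex}
Let $C\subset(M,\w)$ be a connected symplectic surface with $c_1(C)>0$ and $C\cdot C>0$.
\begin{enumerate}
\item If $M$ is rational, or irrational ruled with $h\ge2$, then $(\w,C)$ can be deformed, through pairs of a symplectic form and a symplectic surface, to a K\"ahler form and a complex curve.
\item If $M$ is rational and $c_1\cdot[\w]>0$, then $C$ is a complex curve for some K\"ahler structure with form $\w$.
\end{enumerate}
\end{cor}

For $\CP^2$, Theorem \ref{main} says directly that a symplectic surface of any degree is Hamiltonian isotopic to an algebraic curve. The theorem also bears on isotopy of maps: such surfaces never detect the smoothly trivial symplectic mapping classes sought in \cite{BL}.

\begin{cor}\label{maps}
Let $C$ be a connected symplectic surface with $c_1(C)>0$. Every symplectomorphism that fixes $[C]$ is Hamiltonian isotopic to one that preserves $C$.
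\end{cor}

\subsection{Techniques of proof}

The usual approach chooses a path $J_t$ of tame almost complex structures and tries to follow a holomorphic curve along it. The curve may degenerate to a cycle with multiple components, whose smoothings are not understood. The degree bounds of \cite{ST} come from this difficulty. We do not follow any curve, and we need to know only the dimension of the set of singular cycles.

The model is the projection of a linear system from one of its members. On a complex rational surface, the kernel of the restriction map
\[
H^0(M,\mO(C))\longrightarrow H^0(C,\mO(C)|_C)
\]
is spanned by the equation of $C$. When $c_1(C)>0$ the target has dimension $k=\dim|C|$. So restriction gives a section of $\mO(1)^{\oplus k}$ over $|C|=\CP^k$ whose only zero is $C$.

Our main observation is that this section survives when $J$ is not integrable. By positivity of intersections, a cycle other than $C$ still cuts an effective divisor of degree $C\cdot C$ on $C$. If $C$ has genus $g$, the condition $c_1(C)>0$ says exactly that this degree exceeds $2g-2$. All line bundles of that degree then have the same number of sections. The proof has three steps.

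(a) The $J_t$-cycles form a compact space. It consists of a $(2k+1)$-manifold of embedded curves and a singular set of dimension at most $2k-1$.

(b) This space carries a vector bundle of real rank $2k$. Each embedded $J_t$-curve $C$ gives a section over the $J_t$-cycles whose only zero is $C$.

(c) We interpolate between the sections given by $C_0$ and $C_1$. The zero set can be kept off the singular set, and it then contains an arc from $C_0$ to $C_1$.

For $\mS=\emptyset$, step (a) is the dimension count behind the Gromov invariant \cite{Tau2,McD97}; compare \cite{MO} for counts in the presence of nongeneric curves. Step (b) uses the Hodge-theoretic Abel--Jacobi map for cycles, in the spirit of \cite{Hit}, and the classical Picard bundles \cite{ACGH}. Symmetric products and Abel--Jacobi maps were used in a different way by Donaldson and Smith \cite{DS} to count symplectic surfaces.

\section{The space of cycles and its stratification}\label{s:cycles}

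\subsection{Notation and background}

For a class $Q$ put
\[
d(Q)=\tfrac12\big(Q\cdot Q+c_1(Q)\big),\qquad p_a(Q)=1+\tfrac12\big(Q\cdot Q-c_1(Q)\big).
\]
A \emph{$J$-curve} is the image of a simple $J$-holomorphic map from a closed connected Riemann surface. Its genus is that of the domain. The genus is at most $p_a$, with equality exactly for embedded curves. A \emph{$J$-cycle} is a finite sum $Z=\sum m_aZ_a$ of distinct $J$-curves with positive integer multiplicities, and $|Z|$ is its support. We refer to \cite{MS12,Wen} for adjunction, positivity of intersections, compactness and generic transversality.

Fix a class $A$ with $c_1(A)>0$ that contains a connected symplectic surface, and write
\[
g=p_a(A),\qquad n=A\cdot A=2g-2+c_1(A),\qquad k=d(A)=n+1-g .
\]
If $n<0$, the surface is an exceptional sphere, and Theorem \ref{main} is due to McDuff \cite{McD90}. From now on $n\ge0$. Then
\[
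n>2g-2,\qquad k\ge\max(g,1).
\]

In Sections \ref{s:cycles}--\ref{s:proof} we work with the following data:
\begin{itemize}
\item smooth paths $\w_t$ and $J_t$, $t\in[0,1]$, with $\w_t$ symplectic and taming $J_t$;
\item a finite union $\mS=\bigcup S_j$, possibly empty, of embedded curves that are holomorphic for every $J_t$ and satisfy \eqref{sec};
\item an embedded $J_0$-curve $C_0$ in the class $A$.
\end{itemize}
We use four known facts.

\smallskip
(F1) A real-linear Cauchy--Riemann operator on a line bundle of degree $n>2g-2$ over a surface of genus $g$ is onto \cite{HLS}. Its kernel has real dimension $2k$. Nonzero elements of the kernel have isolated zeros of positive index.

\smallskip
(F2) $M$ is rational or ruled, because it contains $C_0$ \cite{Liu,MS96}. So $H_1(M;\ZZ)$ is free and $b^+=1$. By the light cone lemma, two classes of nonnegative square and positive area pair nonnegatively. In the irrational case, $J_t$-curves pair nonnegatively with $F$, and spheres pair to zero.

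\smallskip
(F3) The class $E$ of an exceptional $J_t$-sphere is represented by a $J_0$-cycle \cite{McD90}. Every $J_0$-cycle meets $C_0$ nonnegatively, since $n\ge0$. Hence $A\cdot E\ge0$, and likewise $A\cdot S_j\ge0$.

\smallskip
(F4) Let $Q$ satisfy $d(Q)\ge0$ and $[\w_0]\cdot(K-Q)<0$. In the irrational case assume also $Q\cdot F\ne-1$. Then through any $d(Q)$ points there is a $J_0$-cycle in the class $Q$, empty if $Q=0$. This follows from the wall crossing formula \cite{LLw} and Taubes's theorem \cite{Tau1}; see \cite[Section 2]{Zha} for tame almost complex structures. We need it only when $\mS\ne\emptyset$.

\subsection{The compactified moduli space}

\begin{dfn}
Let $\mM$ be the space of pairs $(t,C)$, where $C$ is an embedded $J_t$-curve in the class $A$. Let $\mZ$ be its closure in the product of $[0,1]$ with the space of $2$-currents, in the weak topology. We write $\mM_t$ and $\mZ_t$ for the fibers over $t$.
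\end{dfn}

By (F1), $\mM$ is a smooth $(2k+1)$-manifold with boundary $\mM_0\sqcup\mM_1$, and $t$ is a submersion. The tangent space of $\mM_t$ at $C$ is the kernel of the normal Cauchy--Riemann operator of $C$.

\begin{lma}\label{compact}
The space $\mZ$ is compact and metrizable. Its points are pairs $(t,Z)$, where $Z$ is a $J_t$-cycle in the class $A$ with connected support. The support is continuous in the Hausdorff metric, and $\mM$ is an open subspace of $\mZ$.
\end{lma}

\begin{proof}
The curves in $\mM$ have bounded area and genus $g$. So every sequence in $\mM$ has a subsequence that converges to a stable map, both as currents and in the Hausdorff metric. This gives the first two assertions, and a diagonal argument gives the continuity of the support.

Suppose the limit cycle is an embedded curve of multiplicity one. Its genus is $g$, so the stable map has no other component, and the convergence is smooth. Thus $\mZ$ induces the manifold topology on $\mM$. A dense locally compact subspace of a Hausdorff space is open.
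\end{proof}

\subsection{Stratification of the singular cycles}

\begin{dfn}\label{regular}
The path $J_t$ is \emph{regular} if the following holds for every finite list of classes $A_a$ and genera $g_a$. The tuples $(t,Z_1,\dots,Z_r)$, where $0<t<1$ and the $Z_a$ are distinct $J_t$-curves outside $\{S_j\}$ with these classes and genera, form a manifold of dimension
\[
1+2\sum_a\big(c_1(A_a)+g_a-1\big).
\]
\end{dfn}

Each such curve has injective points off $\mS$. So any path can be made regular by a small perturbation that fixes $J_0$ and $J_1$ and vanishes along $\mS$.

\begin{prp}\label{dimension}
For a regular path, the part of $\mZ\setminus\mM$ over $0<t<1$ has covering dimension at most $2k-1$.
\end{prp}

\begin{proof}
Let $(t,Z)$ be a point of this set. A component $Z_a\not\subset\mS$, of class $A_a$ and genus $g_a$, satisfies
\[
d(A_a)\ge c_1(A_a)+g_a-1\ge0 .
\]
Since $A_a\cdot A_a=d(A_a)+p_a(A_a)-1$, either $A_a\cdot A_a\ge0$ or $Z_a$ is an exceptional sphere.

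Write $A=P+Y$, where $P=\sum m_aA_a$ collects the components that are not in $\mS$ and have nonnegative square. Sums over $a$ now refer to these components. The rest of $Z$, of class $Y$, consists of exceptional spheres, which have index zero, and of the fixed curves $S_j$. So $(t,Z)$ comes from a manifold of dimension $1+2\iota$, where
\[
\iota=\sum_a\big(c_1(A_a)+g_a-1\big).
\]
There are countably many such manifolds. Each maps continuously and locally injectively to the space of pairs $(t,Z)$, so its image is a countable union of compact sets of dimension at most $1+2\iota$. By the sum theorem \cite[1.5.3]{Eng}, it suffices to show that $\iota\le k-1$.

Expanding $d(P)$ gives
\begin{equation}\label{expand}
\begin{split}
2d(P)-2\sum_a d(A_a)={}&\sum_a(m_a-1)\big(m_aA_a\cdot A_a+2d(A_a)\big)\\
&+2\sum_{a<b}m_am_b\,A_a\cdot A_b .
\end{split}
\end{equation}
All terms on the right are nonnegative. Hence $\iota\le\sum d(A_a)\le d(P)$.

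\emph{Case 1: $Y=0$.} Here $d(P)=k$. If $Z$ has several components, then some $A_a\cdot A_b$ is positive, because $|Z|$ is connected. If $Z=mZ_1$ with $m\ge2$, then $c_1(A_1)>0$ and so $d(A_1)>0$. In both cases \eqref{expand} is positive. Otherwise $Z$ is a curve that is not embedded, its genus is less than $g$, and again $\iota<k$.

\emph{Case 2: $Y\ne0$ consists of exceptional spheres.} Then
\[
2k-2d(P)=P\cdot Y+A\cdot Y+c_1(Y)>0
\]
by positivity of intersections and (F3). This completes the proof when $\mS=\emptyset$.

\emph{Case 3: $Y\ne0$ is arbitrary.} Put $e=A\cdot Y$. By (F3) we have $e\ge0$. By (F2) we have $A\cdot P\ge0$, so $e\le n$. Since
\[
k-d(P)=e+1-p_a(Y),
\]
we must show that $p_a(Y)\le e$.

Suppose first that $M$ is irrational ruled and $Y\cdot F=1$. Then $Y$ contains some $S_j$ with $S_j\cdot F=1$, so $e\ge h$ by \eqref{sec}. In a standard basis $Y=B+qF-\sum l_iE_i$, where $B$ is a section class. Thus $p_a(Y)=h-\frac12\sum l_i(l_i-1)\le h\le e$.

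In the remaining cases suppose that $p_a(Y)>e$, and let $Q=K+Y$. Then $d(Q)=p_a(Y)-1\ge e$. The class $K-Q=-Y$ has negative $\w_0$-area by (F3), and $Q\cdot F=Y\cdot F-2\ne-1$ in the irrational case. By (F4), some $J_0$-cycle in the class $Q$ passes through $e$ distinct points of $C_0$. If it does not contain $C_0$, then $Q\cdot A\ge e$. If it does, then $Q\cdot A\ge n\ge e$. Both contradict $Q\cdot A=e-c_1(A)<e$.
\end{proof}

\section{A vector bundle on the space of cycles}\label{s:bundle}

We often omit $t$ from the notation for a point of $\mZ$.

\subsection{Equations for cycles}

Fix a Riemannian metric on $M$ and a Hermitian line bundle $L$ with $c_1(L)=A$. Fix a unitary connection $\nabla$ on $L$, with curvature $-2\pi i\Theta$. Let $\mH$ be the space of real harmonic $1$-forms, and $\Lambda\subset\mH$ the lattice of forms with integer periods. Choose $x_0\in M$, and for $\lambda\in\Lambda$ put $\gamma_\lambda(x)=\exp(2\pi i\int_{x_0}^x\lambda)$. The group $G=S^1\times\Lambda$ acts on $\mH\times C^0(M;L)$ by
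\[
(\zeta,\lambda)\cdot(\tau,s)=(\tau+\lambda,\ \zeta\gamma_\lambda s).
\]
For rational $M$ we have $\mH=0$ and $G=S^1$, and $\tau$ can be ignored throughout.

\begin{lma}\label{equations}
There are a principal $G$-bundle $\widetilde\mZ\to\mZ$ and a continuous equivariant map
\[
(\tau,s):\widetilde\mZ\longrightarrow\mH\times C^0(M;L)
\]
with the following property. Over a cycle $Z$, the section $s$ vanishes exactly on $|Z|$. Its winding number along the boundary of an oriented disc $\Delta$ with $\partial\Delta\cap|Z|=\emptyset$ is $\Delta\cdot Z$.
\end{lma}

\begin{proof}
Let $\delta_Z$ be the current of integration over $Z$, let $\mathbf G$ be the Green operator, and put $\alpha_Z=d^*\mathbf G(\delta_Z-\Theta)$. The current $\delta_Z-\Theta$ is exact, so it equals $d\alpha_Z$. The kernel of $d^*\mathbf G$ is smooth off the diagonal. Hence $\alpha_Z$ is a smooth $1$-form on $M\setminus|Z|$. By Lemma \ref{compact} it depends continuously on $Z$, uniformly on compact sets away from the support.

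The connection $\nabla-2\pi i\alpha_Z$ is flat on $M\setminus|Z|$. For a smooth $2$-chain $\Delta$ with boundary in $M\setminus|Z|$, Stokes' theorem gives
\begin{equation}\label{stokes}
\int_{\partial\Delta}\alpha_Z+\int_\Delta\Theta=\Delta\cdot Z\in\ZZ .
\end{equation}
So the holonomy along $\partial\Delta$ is trivial. The holonomy is therefore a character of the free abelian group $H_1(M;\ZZ)$, and it is continuous in $Z$. Thus there is $\tau\in\mH$, unique modulo $\Lambda$, such that $\nabla-2\pi i(\alpha_Z+\tau)$ has trivial holonomy.

Let $\widetilde\mZ$ be the set of triples $(Z,\tau,u)$, where $u$ is a parallel unit section for this connection over $M\setminus|Z|$. Since $M\setminus|Z|$ is connected, $G$ acts freely and transitively on the fibers. Local trivializations come from choosing $\tau$ continuously and prescribing $u$ at a point outside the support. In them $u$ varies continuously, uniformly on compact sets away from the support. Hence $s=\dist(\cdot,|Z|)\,u$ varies continuously in $C^0(M;L)$. Its winding number along $\partial\Delta$ is the left side of \eqref{stokes}.
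\end{proof}

\subsection{Positive sections on a curve}

Let $C\in\mM_t$. It is a Riemann surface of genus $g$, and $N=L|_C$ has degree $n$. For $\tau\in\mH$, let $\dbar_\tau$ be the $(0,1)$-part of $\nabla-2\pi i\tau$ on $C$, and put
\[
V_\tau=\ker\dbar_\tau\subset C^\infty(C;N).
\]
Since $n>2g-2$, these spaces form a complex vector bundle of rank $k$ over $\mH$. Multiplication by $\zeta\gamma_\lambda$ maps $V_\tau$ to $V_{\tau+\lambda}$.

Let $\mP$ be the set of continuous sections of $N$ that have finitely many zeros, all of positive index. We give it the sup norm $\|\cdot\|$. The next lemma retracts $\mP$ onto holomorphic sections.

\begin{lma}\label{retract}
There are maps $\Psi_\tau:\mP\cup\{0\}\to V_\tau$ such that
\begin{enumerate}
\item $\Psi_\tau(\xi)$ is continuous in $(\tau,\xi)$, and $\|\Psi_\tau(\xi)\|=\|\xi\|$;
\item $\Psi_\tau(\xi)=\xi$ for $\xi\in V_\tau$;
\item $\Psi_{\tau+\lambda}(\zeta\gamma_\lambda\xi)=\zeta\gamma_\lambda\Psi_\tau(\xi)$ for $(\zeta,\lambda)\in G$.
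\end{enumerate}
\end{lma}

\begin{proof}
For a harmonic $(0,1)$-form $\beta$ on $C$, put $V_{\tau,\beta}=\ker(\dbar_\tau+\beta)$. These spaces also have dimension $k$, so they form a smooth vector bundle over the vector space of pairs $(\tau,\beta)$.

Recall the description of $\Pic^n(C)$ by harmonic forms. For fixed $\tau$, every effective divisor of degree $n$ is the divisor of some nonzero $\sigma\in V_{\tau,\beta}$. The pair $(\beta,\CC\sigma)$ is unique up to a free action of $H^1(C;\ZZ)$, which multiplies $\sigma$ by harmonic maps $C\to S^1$. So the triples $(\tau,\beta,\CC\sigma)$ form a covering space of $\mH\times\Sym^nC$ with this deck group.

A section $\xi\in\mP$ has an effective zero divisor $D\in\Sym^nC$. It depends continuously on $\xi$, because all indices are positive. If $\sigma$ has divisor $D$, then $\sigma/\xi:C\setminus D\to\CC^*$ has winding number zero around each point of $D$. Its homotopy class therefore comes from $H^1(C;\ZZ)$. So there is exactly one pair $(\beta,\CC\sigma)$ for which
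\[
\sigma=e^f\xi\qquad\text{with $f$ continuous on $C\setminus D$.}
\]
This pair is continuous in $(\tau,\xi)$. Indeed, it is singled out in the covering space by winding numbers along finitely many loops that avoid $D$, and these are locally constant.

The function $f$ is determined up to a complex constant. We fix the constant, and with it $\sigma$, by requiring
\[
\int_C\max\big(|\xi|-\tfrac12\|\xi\|,\,0\big)\,f\;d\mathrm{vol}=0 .
\]
The weight is supported away from $D$, so $\sigma$ is continuous in $(\tau,\xi)$.

Give the bundle $V_{\tau,\beta}$ the connection defined by $L^2$-orthogonal projection. Transport $\sigma$ along the segment from $(\tau,\beta)$ to $(\tau,0)$, and multiply the result by the positive number that gives it norm $\|\xi\|$. This defines $\Psi_\tau(\xi)$, and we set $\Psi_\tau(0)=0$. Then (1) holds. If $0\ne\xi\in V_\tau$, then $\beta=0$ and $f=0$, which gives (2). The action of $G$ leaves $\beta$, $f$ and the weight unchanged, and it is unitary on $L^2$. This gives (3).
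\end{proof}

\subsection{The bundle and its sections}

For $C\in\mM_t$, define a complex vector bundle of rank $k$ over all of $\mZ$ by
\[
\mE_C=\big\{(\tilde Z,\sigma):\ \tilde Z\in\widetilde\mZ,\ \sigma\in V_{\tau(\tilde Z)}\big\}\big/G .
\]

\begin{lma}\label{independent}
The isomorphism class of $\mE_C$ does not depend on $(t,C)\in\mM$.
\end{lma}

\begin{proof}
Let $\mV_C$ be the quotient by $\Lambda$ of the bundle $(V_\tau)_{\tau\in\mH}$. It is a bundle over the torus $T=\mH/\Lambda$. An isomorphism $\mV_C\cong\mV_{C'}$ lifts to a $G$-equivariant isomorphism over $\mH$, and so induces $\mE_C\cong\mE_{C'}$. If $M$ is rational, $T$ is a point and we are done.

Let $M$ be irrational ruled, so that $\dim T=2h$. The bundle $\mV_C$ is the index bundle of $\dbar$ on $C$, twisted by the line bundle $\mathbb L=(\mH\times L)/\Lambda$ over $T\times M$. The families index theorem \cite{AS} gives
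\[
\ch(\mV_C)=\ch(\mathbb L)/A+(1-g)\,\ch(\mathbb L)/[\mathrm{pt}],
\]
where $/$ is the slant product. This does not depend on $C$. The $K$-theory of $T$ is torsion free, so the bundles $\mV_C$ are all stably isomorphic.

If $n=0$, then $k=1$, and stably isomorphic line bundles are isomorphic. If $n>0$, then $A\cdot F\ne0$. So $C$ maps to the base with nonzero degree, and $h\le g\le k$. Stably isomorphic complex bundles of rank $k$ over a complex of dimension at most $2k$ are isomorphic.
\end{proof}

\begin{prp}\label{section}
Let $C\in\mM_t$. Over $\mZ_t$, the bundle $\mE_C$ has a continuous section whose only zero is $C$. The index of this zero is $\pm1$.
\end{prp}

\begin{proof}
A cycle $Z\in\mZ_t$ other than $C$ does not contain $C$, because the two have the same area. By positivity of intersections and Lemma \ref{equations}, $s|_C\in\mP$ over such a cycle. Over $Z=C$ we have $s|_C=0$. By Lemma \ref{retract}, the map
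\[
\tilde Z\longmapsto\Psi_\tau(s|_C)
\]
is continuous and equivariant, and it vanishes only over $C$. So it defines a section whose only zero is $C$.

It remains to find the index. Let $p:\nu\to C$ be the normal bundle, and $D_C$ the normal Cauchy--Riemann operator. Identify a tubular neighborhood $U$ of $C$ with a disc bundle in $\nu$. A neighborhood of $C$ in $\mZ_t$ is parametrized by a small closed ball $B\subset\ker D_C$. The curve $Z_x$ given by $x\in B$ is the graph of a section $\xi_x=x+o(|x|)$ of $\nu$. Lift $B$ to $\widetilde\mZ$, which gives a continuous family $(\tau_x,s_x)$.

Deforming $\tau_x$ linearly to $\tau_0$, we see that the index is, up to sign, the degree of
\[
\partial B\longrightarrow V_{\tau_0}\setminus\{0\},\qquad x\longmapsto\Psi_{\tau_0}(s_x|_C).
\]
We will deform $x\mapsto s_x|_C$, through maps $\partial B\to\mP$, to the restriction of a real-linear isomorphism $\ker D_C\to V_{\tau_0}$. By Lemma \ref{retract}(2), the degree is then $\pm1$.

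\emph{Step 1.} The section $r_x(v)=v-\xi_x(p(v))$ of $p^*\nu$ over $U$ vanishes exactly on $Z_x$. Choose a smooth isomorphism $L|_U\cong p^*\nu$ of complex line bundles. The function $s_0/r_0$ on $U\setminus C$ has winding number zero around $C$. So its homotopy class is pulled back from $H^1(C;\ZZ)$. After changing the isomorphism by a map $C\to S^1$, this class is zero.

The sets $U\setminus Z_x$ form a trivial fiber bundle over $B$. Hence $s_x=e^{f_x}r_x$ on its total space, for a continuous function $f$. For $\theta\in[0,1]$, the section $e^{\theta f_x}r_x$ has pointwise norm $|s_x|^\theta|r_x|^{1-\theta}$. It therefore extends by zero across $Z_x$, continuously in all variables. For $x\ne0$ its restriction to $C$ has the same zeros and indices as $s_x|_C$. This deforms $s_x|_C$ to $r_x|_C=-\xi_x$ within $\mP$.

\emph{Step 2.} The sections $-\xi_{\epsilon x}/\epsilon$, for $0<\epsilon\le1$, lie in $\mP$. As $\epsilon\to0$ they converge to $-x$, uniformly for $x\in\partial B$. By (F1), $-x\in\mP$.

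\emph{Step 3.} The operators $(1-\theta)D_C+\theta\dbar_{\tau_0}$ are real-linear Cauchy--Riemann operators on $N\cong\nu$. By (F1), their kernels form a vector bundle over $[0,1]$, and all nonzero elements of these kernels lie in $\mP$. A trivialization of this bundle deforms $x\mapsto-x$ to a linear isomorphism onto $V_{\tau_0}$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{relative}}\label{s:proof}

\begin{prp}\label{connected}
Let the path $J_t$ be regular, and let $C_1\in\mM_1$. Then $(0,C_0)$ and $(1,C_1)$ lie in the same component of $\mM$.
\end{prp}

\begin{proof}
By Lemma \ref{independent}, we may identify $\mE_{C_0}$ and $\mE_{C_1}$ with a single bundle $\mE$ over $\mZ$, of real rank $2k$. Proposition \ref{section} gives a section $\phi$ over $\mZ_0\sqcup\mZ_1$. Its only zeros are $(0,C_0)$ and $(1,C_1)$, and both have index $\pm1$.

We first extend $\phi$ without zeros over the compact set $X=\mZ\setminus\mM$. Recall the following fact \cite[1.9.2]{Eng}. If $X'$ is a closed subset of a compact metric space $X''$ and $\dim(X''\setminus X')\le m$, then every map $X'\to S^m$ extends to $X''$. The same then holds with target $\RR^{m+1}\setminus\{0\}$. Cover $X$ by finitely many closed sets over which $\mE$ is trivial. By Proposition \ref{dimension}, the fact applies with $m=2k-1$ on each of them in turn. This gives the extension.

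Now extend $\phi$ arbitrarily from the closed set $\mZ_0\cup\mZ_1\cup X$ to $\mZ$. Its zero set is a compact subset of $\mM$.

Let $\mW$ be the component of $\mM$ that contains $(0,C_0)$. Give $\mE|_{\mW}$ a smooth structure. Perturb $\phi$ near its zero set so that it is smooth and transverse to zero there, on $\mW$ and on $\partial\mW$. The new zero set in $\mW$ is a compact $1$-manifold, so it has an even number of boundary points. An odd number of them lie near $(0,C_0)$, and the others lie near $(1,C_1)$. Therefore $(1,C_1)\in\mW$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\w_t=\w$ and $\mS=\emptyset$.

(1) Let $C_1$ be a second connected symplectic surface in the class $A$. Choose tame $J_0$ and $J_1$ that make $C_0$ and $C_1$ holomorphic, and join them by a regular path. By Proposition \ref{connected}, a smooth path in $\mM$ joins the two curves. This is an isotopy through symplectic surfaces. Any such isotopy is induced by a Hamiltonian isotopy of $M$; see the introduction of \cite{ST}.

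(2) Let $J$ be generic, so that the spaces in Definition \ref{regular}, taken without the parameter, are manifolds of the expected dimension. Join $J_0$ to $J_1=J$ by a regular path. The count in Proposition \ref{dimension} then gives $\dim(\mZ_1\setminus\mM_1)\le2k-2$.

Suppose that $\mM_1$ is empty. Repeat the proof of Proposition \ref{connected} with $\phi$ prescribed only over $\mZ_0$. We obtain a compact $1$-manifold with an odd number of boundary points, which is impossible. So $J$ has an embedded curve in the class $A$.

The constant path at $J$ is regular. For this path, Proposition \ref{connected} says that any two embedded $J$-curves in the class $A$ lie in the same component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{relative}]
For $i=0,1$, let $J_i$ be tame and make $C_i$ and all the $S_j$ holomorphic. We join them by Gompf's averaging \cite{Gom}. The endomorphism $I_t=(1-t)J_0+tJ_1$ satisfies $\w(v,I_tv)>0$ for $v\ne0$, so it has no real eigenvalue. Put
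\[
J_t=\frac1\pi\,\mathrm{p.v.}\!\int_{\RR}(r-I_t)^{-1}\,dr .
\]
This acts by $\pm i$ on the generalized eigenspaces of $I_t$. So it is a path of almost complex structures from $J_0$ to $J_1$ that preserves each $TS_j$. It is tame, because $\w(v,(r-I_t)^{-1}v)=\w(y,I_ty)>0$ for $v=(r-I_t)y\ne0$.

Perturb the path generically, fixing its ends and its values along $\mS$. It becomes regular. Jet evaluation maps are also generically transverse for such perturbations \cite{Bar,CM}. Consider the curves in $\mM$ that are tangent to $\mS$, pass through one of its finitely many singular points, or equal some $S_j$. By this transversality, over $0<t<1$ they are covered by countably many smooth images of manifolds of dimension at most $2k-1$. They form a closed set that contains neither $(0,C_0)$ nor $(1,C_1)$. So the path in $\mM$ given by Proposition \ref{connected} can be chosen to avoid them.
\end{proof}

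\begin{proof}[Proof of Corollary \ref{maps}]
Apply Theorem \ref{main} to $C$ and its image.
\end{proof}

\section{Complex representatives}

\subsection{Proof of Corollary \ref{complex}}

The symplectic form on a rational or ruled manifold is unique up to deformation and diffeomorphism \cite{LL95,LL01}. For (1), it is therefore enough to find a K\"ahler surface $X$ in the deformation class of $\w$ that has a smooth connected curve in the class $A=[C]$. Proposition \ref{connected}, applied along the deformation, then joins $C$ to that curve.

\emph{Rational manifolds.} On $S^2\times S^2$, the class $A$ is ample for the product structure, and the form is diffeomorphic to a product form. Both parts follow from Bertini's theorem and Theorem \ref{main}.

Otherwise, let $X$ be the blow-up of $\CP^2$ at very general points of a smooth cubic. Let $D$ be the proper transform of the cubic, which is anticanonical. The restriction $\Pic X\to\Pic D$ is injective, so every other irreducible curve meets $D$. By adjunction, such a curve is exceptional or has nonnegative square. Since $A\cdot D=c_1(A)>0$, (F2) and (F3) show that $A$ is nef.

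On this surface, Harbourne's theorem \cite[Theorem III.1]{Har} gives the following. The system $|A|$ has no base points if $A\cdot D\ge2$. If $A\cdot D=1$, it has no fixed component and a single base point, which lies on $D$. In the second case a general member meets $D$ transversally, so it is smooth at the base point. Thus a general member of $|A|$ is smooth. It is connected because $A$ is nef and big.

For (2), assume $c_1\cdot[\w]>0$. Then $[\w]$ is positive on $D$, on exceptional curves, and on curves of nonnegative square. By the Nakai--Moishezon criterion it is a K\"ahler class on $X$. Cohomologous deformation equivalent forms on $M$ are isotopic \cite{McD98}, so we may take $\w$ itself to be the K\"ahler form. By Theorem \ref{main}, a Hamiltonian diffeomorphism carries $C$ to a complex curve. Pull back the complex structure.

\emph{Irrational ruled manifolds with $h\ge2$.} Let $\Sigma$ be a curve of genus $h$ and $R$ a line bundle on it. Let $X$ be the blow-up of $\mathbb P(R\oplus\mO)$ at points of the zero section over distinct points $z_i\in\Sigma$, with exceptional classes $E_i$. The deformation class prescribes only the number of points and the parity of $\deg R$. Let $\Sigma_0$ and $\Sigma_\infty$ be the proper transforms of the two sections. Then
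\[
-K=\Sigma_0+\Sigma_\infty+(2-2h)F .
\]
Put $p=A\cdot F>0$ and $m_i=A\cdot E_i$. By (F3), $0\le m_i\le p$.

If $p=1$, we may exchange $E_i$ with $F-E_i$ to make all $m_i$ zero. Then $A=[\Sigma_\infty]$ for a suitable $\deg R$.

Let $p\ge2$. Changing $\deg R$ by $2$ changes $A\cdot\Sigma_\infty$ by $p$, so we can arrange $h\le A\cdot\Sigma_\infty<h+p$. Then
\[
A\cdot\Sigma_0=c_1(A)+p(2h-2)-A\cdot\Sigma_\infty\ge2+p(2h-3)-h\ge h .
\]
Let $w$ be the fiber coordinate of $R$. For a line bundle $R'$ of the appropriate degree, a linear system in the class $A$ is given by the equations $\sum_{j=0}^p a_jw^j=0$, where
\[
a_j\in H^0(\Sigma,R_j),\qquad R_j=R'\otimes R^{-j}\Big(-\sum_i\max(m_i-j,0)\,z_i\Big).
\]
The degree of $R_j$ is concave in $j$, with end values $A\cdot\Sigma_0$ and $A\cdot\Sigma_\infty$. So it is always at least $h$, and $\Sym^{\deg R_j}\Sigma\to\Pic^{\deg R_j}\Sigma$ is onto.

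For general $R$ and $R'$, each $R_j$ thus has a section with simple zeros away from the $z_i$, and we can take $a_0$ and $a_p$ without common zeros. The terms with $j=0,m_i,p$ have no common zero on the fiber over $z_i$. So the only base points lie on $\Sigma_0\cup\Sigma_\infty$, at simple zeros of $a_0$ or $a_p$, where a general member is smooth. By Bertini's theorem a general member is smooth everywhere. It is connected because $A$ is nef and big. \qed

\subsection{Discussion and remarks}

\begin{rmk}
The construction of the section depends on $c_1(A)>0$ through the inequality $n>2g-2$. When $c_1(A)=0$, the dimension of $V_{\tau,\beta}$ jumps at the canonical bundle of $C$, and the transport in Lemma \ref{retract} is not defined. The tori in the introduction show that the conclusion can then fail.
\end{rmk}

\begin{rmk}
When $H_1(M;\ZZ)=0$ and $\mS=\emptyset$, the proof uses neither (F2) nor (F4). In that case Theorem \ref{main} is independent of Seiberg--Witten theory.
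\end{rmk}

\begin{rmk}
Theorem \ref{main} includes elliptic ruled surfaces, but for them we have not constructed a complex representative of each class. Theorem \ref{relative} keeps the curves $S_j$ fixed and does not classify them. In particular, it says nothing about the isotopy classes of the negative curves that label the strata in \cite{BL}. Nor do we compute higher homotopy groups of the space of symplectic surfaces.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{AAK} A. Akhmedov, D. Auroux and L. Katzarkov, \emph{Canonical symplectic forms on Horikawa surfaces}, arXiv:2612.00600.

\bibitem{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, \emph{Geometry of algebraic curves, I}, Springer, 1985.

\bibitem{AS} M. Atiyah and I. Singer, \emph{The index of elliptic operators, IV}, Ann. of Math. 93 (1971).

\bibitem{Aur} D. Auroux, \emph{Symplectic 4-manifolds, singular plane curves, and isotopy problems}, arXiv:math/0411233.

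\bibitem{Bar} J.-F. Barraud, \emph{Courbes pseudo-holomorphes \'equisinguli\`eres en dimension 4}, Bull. Soc. Math. France 128 (2000).

\bibitem{BL} O. Buse and J. Li, \emph{Symplectic isotopy on non-minimal ruled surfaces}, arXiv:2010.04616.

\bibitem{CM} K. Cieliebak and K. Mohnke, \emph{Symplectic hypersurfaces and transversality in Gromov--Witten theory}, J. Symplectic Geom. 5 (2007).

\bibitem{DS} S. Donaldson and I. Smith, \emph{Lefschetz pencils and the canonical class for symplectic four-manifolds}, Topology 42 (2003).

\bibitem{Eng} R. Engelking, \emph{Dimension theory}, North-Holland, 1978.

\bibitem{FS} R. Fintushel and R. Stern, \emph{Symplectic surfaces in a given homology class}, J. Differential Geom. 52 (1999).

\bibitem{GS} M. Golla and L. Starkston, \emph{The symplectic isotopy problem for rational cuspidal curves}, Compos. Math. 158 (2022).

\bibitem{Gom} R. Gompf, \emph{Toward a topological characterization of symplectic manifolds}, J. Symplectic Geom. 2 (2004).

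\bibitem{Gro} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem{Har} B. Harbourne, \emph{Anticanonical rational surfaces}, Trans. Amer. Math. Soc. 349 (1997).

\bibitem{Hit} N. Hitchin, \emph{Lectures on special Lagrangian submanifolds}, AMS/IP Stud. Adv. Math. 23, 2001.

\bibitem{HLS} H. Hofer, V. Lizan and J.-C. Sikorav, \emph{On genericity for holomorphic curves in four-dimensional almost-complex manifolds}, J. Geom. Anal. 7 (1997).

\bibitem{LLw} T.-J. Li and A.-K. Liu, \emph{General wall crossing formula}, Math. Res. Lett. 2 (1995).

\bibitem{LL95} T.-J. Li and A.-K. Liu, \emph{Symplectic structure on ruled surfaces and a generalized adjunction formula}, Math. Res. Lett. 2 (1995).

\bibitem{LL01} T.-J. Li and A.-K. Liu, \emph{Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$}, J. Differential Geom. 58 (2001).

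\bibitem{Liu} A.-K. Liu, \emph{Some new applications of general wall crossing formula, Gompf's conjecture and its applications}, Math. Res. Lett. 3 (1996).

\bibitem{McD90} D. McDuff, \emph{The structure of rational and ruled symplectic 4-manifolds}, J. Amer. Math. Soc. 3 (1990).

\bibitem{McD97} D. McDuff, \emph{Lectures on Gromov invariants for symplectic 4-manifolds}, in Gauge theory and symplectic geometry, Kluwer, 1997.

\bibitem{McD98} D. McDuff, \emph{From symplectic deformation to isotopy}, in Topics in symplectic 4-manifolds, International Press, 1998.

\bibitem{MO} D. McDuff and E. Opshtein, \emph{Nongeneric $J$-holomorphic curves and singular inflation}, Algebr. Geom. Topol. 15 (2015).

\bibitem{MS96} D. McDuff and D. Salamon, \emph{A survey of symplectic 4-manifolds with $b^+=1$}, Turkish J. Math. 20 (1996).

\bibitem{MS12} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second edition, Amer. Math. Soc., 2012.

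\bibitem{She} V. Shevchishin, \emph{Pseudoholomorphic curves and the symplectic isotopy problem}, arXiv:math/0010262.

\bibitem{ST} B. Siebert and G. Tian, \emph{On the holomorphicity of genus two Lefschetz fibrations}, Ann. of Math. 161 (2005).

\bibitem{Sik} J.-C. Sikorav, \emph{The gluing construction for normally generic $J$-holomorphic curves}, Fields Inst. Commun. 35, 2003.

\bibitem{Smi} I. Smith, \emph{Symplectic submanifolds from surface fibrations}, Pacific J. Math. 198 (2001).

\bibitem{Tau1} C. Taubes, \emph{$SW\Rightarrow Gr$: from the Seiberg--Witten equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. 9 (1996).

\bibitem{Tau2} C. Taubes, \emph{Counting pseudo-holomorphic submanifolds in dimension 4}, J. Differential Geom. 44 (1996).

\bibitem{Wen} C. Wendl, \emph{Holomorphic curves in low dimensions}, Lecture Notes in Math. 2216, Springer, 2018.

\bibitem{Zha} W. Zhang, \emph{Moduli space of $J$-holomorphic subvarieties}, Selecta Math. 27 (2021).

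\end{thebibliography}
\end{document}
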